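\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb R}
\newcommand\T{\mathcal T}
\newcommand\Prob{\mathbb P}

\begin{document}

\title[Openness and density of accessibility]{Accessibility is $C^1$-open and $C^r$-dense\\ for partially hyperbolic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every accessible partially hyperbolic flow or diffeomorphism is $C^1$-stably accessible, and that for $1\le r\le\infty$ accessibility is $C^r$-dense among all, volume-preserving, contact, and Hamiltonian partially hyperbolic flows. The center may have any dimension, and neither bunching nor dynamical coherence is assumed.

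As applications, we obtain $C^r$-density of $C^1$-stable transitivity for conservative flows, of $C^1$-stable ergodicity for the center-bunched ones, and of $C^1$-stable accessibility for diffeomorphisms.
\end{abstract}

\maketitle

\section{Introduction}
Pugh and Shub conjectured that accessibility holds on a $C^1$-open and $C^r$-dense set of partially hyperbolic systems (\cite{PughShub}; see \cite[Conjecture 1]{FengUres} for this formulation). Density in the $C^1$ topology is due to Dolgopyat and Wilkinson \cite{DW} for diffeomorphisms. Fisher and Hasselblatt \cite[Theorem 1.1]{FH} carried it over to flows by adapting \cite{DW,ACW}. We prove the full conjecture for flows, and we show that the open set can be taken to consist of \emph{all} accessible flows.

\subsection*{Statement of results}
Throughout, $M$ is a closed connected manifold of dimension $d$.

\begin{theorem}[Accessibility is open]\label{THMOpen}
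An accessible partially hyperbolic $C^1$ diffeomorphism or flow is $C^1$-stably accessible.
\end{theorem}

\begin{theorem}[Accessibility is dense]\label{THMDense}
For $1\le r\le\infty$, accessibility is $C^1$-open and $C^r$-dense among all, volume-preserving, contact, and Hamiltonian partially hyperbolic $C^r$ flows on $M$ (Definition \ref{DEFCategories}).
\end{theorem}

Hamiltonian flows are considered on an energy level. This is the form that the symplectic case of \cite[Theorem 1.1]{FH} has to take:

\begin{proposition}[Symplectic flows]
There are partially hyperbolic flows that preserve a symplectic form on a closed manifold, and none of them is accessible.
\end{proposition}
\begin{proof}
For an example, take the suspension of a hyperbolic element of $SL(2,\mathbb Z)$ times the trivial flow on a circle, with the form $dx\wedge dy+dt\wedge d\vartheta$. If $X\ne0$ preserves a symplectic form $\omega$, then $\iota_X\omega$ is closed and invariant. Invariance forces it to vanish on $E^s\oplus E^u$. Its primitive on the universal cover is therefore constant along lifted $su$-paths. Accessibility would leave this nonconstant continuous function only countably many values.
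\end{proof}

\begin{corollary}[Transitivity and K-property]
Let $2\le r\le\infty$. Among volume-preserving, contact, or Hamiltonian partially hyperbolic $C^r$ flows, a $C^1$-open and $C^r$-dense set consists of topologically transitive flows. The center-bunched flows in this set have the K-property.
\end{corollary}
\begin{proof}
An accessible volume-preserving partially hyperbolic $C^2$ diffeomorphism is topologically transitive \cite{Brin}, and it has the K-property if it is center-bunched \cite[Theorem 0.1]{BW}. Apply this to the time-$t$ maps of the flows from Theorem \ref{THMDense}.
\end{proof}

Density statements do not pass from diffeomorphisms to flows, but they do pass the other way.

\begin{corollary}[Diffeomorphisms]\label{CORDiffeo}
For $1\le r\le\infty$, accessibility is $C^1$-open and $C^r$-dense among partially hyperbolic $C^r$ diffeomorphisms. For $r=\infty$ this also holds among the volume-preserving and among the symplectic ones.
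\end{corollary}
\begin{proof}
It suffices to approximate a smooth $f$. Approximate its suspension by an accessible flow, with return map $g$. In the cyclic cover $M\times\R$, projection along orbits sends the strong bundles of this flow to $g$-invariant bundles close to those of $f$, that is, to the strong bundles of $g$. Hence the iterates of one accessibility class of $g$ cover $M$. Classes are $\sigma$-compact, and a class with interior is open (see Section \ref{SECStability}). By Baire's theorem and connectedness, $g$ is accessible.

In the volume-preserving case $g$ preserves a volume close to the given one, and we conjugate it using Moser's theorem (Remark \ref{REMSmoothing}). In the symplectic case the mapping torus $M_f$ is the zero level of the second coordinate on the symplectic manifold $M_f\times\R$, and Hamiltonian perturbations give symplectic $g$.
\end{proof}

\subsection*{Earlier work}
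Theorem \ref{THMOpen} was known for center dimension $1$ by Didier \cite{Didier} and $2$ by Avila and Viana \cite{AV}; for a flow, one of these dimensions is taken by the flow direction. For diffeomorphisms, $C^r$-density was proved for one-dimensional center in \cite{RRU,BRRTU}, and for higher-dimensional center under additional hypotheses, such as coherence and bunching or pinching, in \cite{HS,LP,LZ}.

Feng and Zhu have recently announced $C^r$-density of stable accessibility for diffeomorphisms with any center dimension. We know this announcement only through the account in \cite[\S\S1.1, 1.3]{RH}, according to which its open sets are open in the $C^r$ topology. We do not use it, and we claim no priority for the density assertion in Corollary \ref{CORDiffeo}. What is added here is $C^1$-openness at every accessible system, and density in the four categories of flows. The centralizer theorem of \cite{FH} relies on the $C^1$ closing lemma, and we do not improve it.

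\subsection*{Outline}
Section \ref{SECStability} is topological. We study the local homology of the map that sends an $su$-path to its endpoint. This gives Theorem \ref{THMOpen}, and it shows that every accessibility class contains a locally closed, locally bisaturated piece. If the class is not open, a ball touches this piece from outside, and short $su$-paths from the point of contact cannot enter the ball.

Section \ref{SECDensity} removes all such points by a random perturbation. With very high probability, each point is the base of many almost closed $su$-loops. Changing one parameter opens such a loop by a prescribed vector. A counting argument then shows that the parameters for which no loop is already open by this vector are very rare.

\section{Background}
A $C^r$ flow $\varphi^t=\varphi_X^t$ is the flow of a $C^r$ vector field $X$. We write $\mathfrak m(A)=\|A^{-1}\|^{-1}$.

\begin{definition}[Partial hyperbolicity]
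A diffeomorphism $f$ is \emph{partially hyperbolic} if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s,E^u\neq0$, and $T\in\mathbb N$ such that at each point
\[
\|Df^T|E^s\|<\min\{1,\mathfrak m(Df^T|E^c)\},\qquad
\max\{1,\|Df^T|E^c\|\}<\mathfrak m(Df^T|E^u).
\]
A flow is partially hyperbolic if its time-1 map is.
\end{definition}
This pointwise condition is $C^1$-open and includes the one in \cite{FH}. For a flow, $X\in E^c$, because bounded invariant sections of $E^s$ and $E^u$ vanish. We put $E^{cu}=E^c\oplus E^u$. The bundles $E^s,E^u$ integrate uniquely to foliations $W^s,W^u$.

\begin{definition}[Accessibility]
An \emph{$su$-path} is a finite concatenation of paths, its \emph{legs}, each lying in a leaf of $W^s$ or $W^u$. The \emph{accessibility class} of $x$ consists of the endpoints of the $su$-paths from $x$. A system is \emph{accessible} if it has only one class, and \emph{$C^1$-stably accessible} if all $C^1$-close systems are accessible.
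\end{definition}

\begin{definition}[The four categories]\label{DEFCategories}
\emph{Volume-preserving} flows preserve a given smooth volume. \emph{Contact} $C^r$ flows are the Reeb flows of $C^{r+1}$ contact forms, with the $C^{r+1}$ topology on forms. For \emph{Hamiltonian} $C^r$ flows, $M$ is a regular level $H^{-1}(0)$ of a $C^{r+1}$ function on a symplectic manifold. We use the $C^{r+1}$ topology on $H$, and we identify nearby levels by a fixed smooth tubular projection.
\end{definition}

\begin{remark}[Smoothing]\label{REMSmoothing}
Smooth flows are dense in each category; for divergence-free fields see \cite{Zuppa}. By Moser's theorem \cite{Moser}, a smooth volume that is $C^\infty$-close to a given one and has the same mass is its image under a diffeomorphism $C^\infty$-close to the identity.
\end{remark}

\begin{remark}[Strong foliations]\label{REMFoliations}
We use three standard facts.
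\begin{enumerate}
\item Local strong leaves are $C^1$ graphs of uniform size. They depend continuously on the point and, in the $C^1$ topology, on the system \cite{HPS}.
\item For $C^2$ systems, local strong holonomies between smooth transversals are H\"older continuous \cite{PSW} and absolutely continuous, with Jacobians bounded away from $0$ and $\infty$ \cite{BP}.
\item For $C^2$ systems, the Jacobian of $\varphi^{-t}$ along a unit ball of an unstable leaf varies by a factor that is bounded independently of $t\ge0$, and likewise for stable leaves (bounded distortion).
\end{enumerate}
The constants in (2) and (3) are uniform on small $C^2$ neighborhoods.
\end{remark}

\section{Stability}\label{SECStability}
In this section we fix a partially hyperbolic $C^1$ diffeomorphism, which may be the time-1 map of a flow. Homology is singular, with coefficients in $\mathbb Z/2$. As in \cite{DW}, stability will come from a map of nonzero degree; the task is to produce one from accessibility alone. The idea that homogeneity should make a sheaf of local homology groups locally constant comes from the theory of homology manifolds \cite{Bredon}.

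\subsection*{Definitions}
Cover $M$ by finitely many foliation charts for $W^s$, with bump functions whose positivity sets still cover $M$, and do the same for $W^u$. Multiply the coordinate vector fields along the plaques by these bump functions. This gives continuous flows $\psi^1,\dots,\psi^\ell$ on $M$, each preserving all leaves of one of the foliations. For every $y$ and $\varepsilon>0$, the points $\psi^1_{t_1}\cdots\psi^\ell_{t_\ell}(y)$ with $|t_i|<\varepsilon$ cover neighborhoods of $y$ in $W^s(y)$ and in $W^u(y)$.

Put $\psi^{i+\ell}=\psi^i$. A \emph{word} is an element $w$ of some $\R^{n\ell}$. It defines the homeomorphism
\[
h_w=\psi^1_{w_1}\circ\dots\circ\psi^{n\ell}_{w_{n\ell}},
\]
and concatenation satisfies $h_{vw}=h_v\circ h_w$. Let $\bar w$ list the negatives of the letters of $w$ in reverse order, with zeros inserted so that each letter belongs to the same flow as before. The $h_w$ act transitively on each accessibility class. So classes are $\sigma$-compact, and a class with an interior point is open.

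Let $P=\bigcup_n\R^{n\ell}$, where words are padded with zeros on the right. We give $P$ the direct limit topology, so each compact set lies in some $\R^{n\ell}$. Fix $x\in M$ and define $e\colon P\to M$ by $e(w)=h_w(x)$. Its image is the class of $x$. For compact $C\subset M$ put
\[
P_C=P\smallsetminus e^{-1}(C),\qquad \T(C)=H_*(P,P_C).
\]
These groups have restriction maps and Mayer--Vietoris sequences. Since chains have compact support, each element of $\T(C)$ extends to a compact neighborhood of $C$, and any two extensions agree on a smaller one.

A chain $c$ in $P$, with support $|c|$, defines $[c]_y\in\T(y)$ for all $y\notin e(|\partial c|)$. The graphs of the sections $y\mapsto[c]_y$ over open sets form a base for a topology on $\T=\bigsqcup_y\T(y)$, and $\T\to M$ is a local homeomorphism. The zero set of a continuous section is open.

\begin{lemma}\label{LEMTransport}
The map $w\mapsto vw$ induces isomorphisms $v_*\colon\T(y)\to\T(h_vy)$. We have $(vw)_*=v_*w_*$ and $\bar v_*=v_*^{-1}$, and zero words act trivially. If $[c]_{y_0}$ is defined and $v_0\in\R^{n\ell}$, then
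\begin{equation}\label{EQTransport}
v_*[c]_y=[v_0c]_{h_vy}\quad\text{for all }(v,y)\text{ near }(v_0,y_0)\text{ in }\R^{n\ell}\times M.
\end{equation}
\end{lemma}
\begin{proof}
Since $e(vw)=h_v(e(w))$, the map $v_*$ is defined, and $(vw)_*=v_*w_*$. On each $\R^{n\ell}$, prefixing $\ell$ zeros is homotopic to the inclusion by a homotopy that does not change $h_w$: starting from the last letter, transfer each letter gradually to the position $\ell$ places to its right. So zero words act trivially. Cancelling the innermost pair of letters repeatedly deforms $\bar vv$ and $v\bar v$ to zero words, through words that define the identity. Thus $\bar v_*=v_*^{-1}$. Finally, as $v$ moves along a short segment to $v_0$, the set $e(|v\,\partial c|)$ stays away from a fixed neighborhood of $h_{v_0}y_0$. This gives \eqref{EQTransport}.
\end{proof}

\subsection*{Local triviality gives a degree}
Call $\T$ \emph{trivial} over an open ball $V$ if each element of each $\T(y)$, $y\in V$, lies on exactly one continuous section over $V$. Then $\T|_V\cong V\times A$ for a discrete graded group $A$.

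\begin{lemma}\label{LEMDegree}
If $\T$ is trivial over a ball $V$ that meets $e(P)$, then $e_*\colon\T_d(y)\to H_d(M,M\smallsetminus\{y\})$ is nonzero for some $y\in V$.
\end{lemma}
\begin{proof}
Let $C\subset V$ be homeomorphic to $[0,1]^k$. Restriction to a point gives a map $\T(C)\to A$, which does not depend on the point since $C$ is connected. We show by induction on $k$ that it is bijective. The case $k=0$ is clear. Otherwise, the claim holds for the slices $[0,1]^{k-1}\times\{t\}$. An element of $A$ is thus realized on each slice, and hence on thin slabs. Cut $C$ into finitely many such slabs. The realizations agree on common slices, so they glue by Mayer--Vietoris. This proves surjectivity, for $C$ and for every slab. It follows that the connecting maps in the Mayer--Vietoris sequence of adjacent slabs $C_1,C_2$ vanish, so $\T(C_1\cup C_2)\to\T(C_1)\oplus\T(C_2)$ is injective. An element of the kernel of $\T(C)\to A$ vanishes on slices, hence on thin slabs, hence on $C$.

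Now take a closed ball $D^d\subset V$ whose interior meets $e(P)$. Recursively write $\partial D^k$ as a union of closed hemispheres $D^{k-1}$ and $D_-^{k-1}$, ending with $D^0=\{y\}$. By the above, $H_*(P_{D_-^{k-1}},P_{D^k})=0$. Excision and the sequence of a triple give
\[
H_q(P_{\partial D^{k-1}},P_{D^{k-1}})\cong H_q(P_{D_-^{k-1}},P_{\partial D^k})\cong H_{q-1}(P_{\partial D^k},P_{D^k}).
\]
Composing these yields $\T_d(y)\cong H_0(e^{-1}(\operatorname{int}D^d))$. The same construction for the identity of $M$ in place of $e$ gives a map $H_d(M,M\smallsetminus\{y\})\to H_0(\operatorname{int}D^d)$, and $e_*$ intertwines the two. Since $e_*\colon H_0(e^{-1}(\operatorname{int}D^d))\to H_0(\operatorname{int}D^d)$ is nonzero, the lemma follows.
\end{proof}

In particular, $\T$ cannot vanish identically, for it would then be trivial. This has a consequence that we need in Section \ref{SECDensity}.

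\begin{proposition}[Closed pieces]\label{PRPPiece}
Every accessibility class contains a nonempty set $K$ that is closed in some open set $W\subset M$ and contains every $su$-path in $W$ that starts in $K$.
\end{proposition}
\begin{proof}
Take a chain $c$ with $[c]_y\ne0$ for some $y$. Let $W=M\smallsetminus e(|\partial c|)$ and $K=\{y\in W:[c]_y\ne0\}$. Then $K$ is closed in $W$, and $K\subset e(|c|)$ lies in the class of $x$. By \eqref{EQTransport} with $v_0=0$, we have $v_*[c]_y=[c]_{h_vy}$ for $y\in W$ and small $v\in\R^\ell$. So membership in $K$ is locally constant along both foliations in $W$.
\end{proof}

\subsection*{Accessibility gives local triviality}
Assume now that $e(P)=M$. All the groups $\T(y)$ are then isomorphic, so we can fix $0\ne\zeta_0=[c]_x\in\T(x)$. Consider the group
\[
G=\{v_*\colon\T(x)\to\T(x)\ :\ h_vx=x,\ v_*\zeta_0=\zeta_0\}.
\]

\begin{lemma}\label{LEMFinite}
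Every orbit of $G$ in $\T(x)$ is finite.
\end{lemma}
\begin{proof}
Let $Z=e^{-1}(x)$. By \eqref{EQTransport}, $w\mapsto w_*\zeta$ and $w\mapsto w_*^{-1}\zeta$ are locally constant on $Z$ for each $\zeta\in\T(x)$. Fix $\zeta$. Since $Z\cap|c|$ is compact, the sets
\[
F=\{w_*^{-1}\zeta:w\in Z\cap|c|\}\qquad\text{and}\qquad F'=\bigcup_{w\in Z\cap|c|}w_*F
\]
are finite. Let $Z'$ be the set of words in $Z$ that act on $F$ in the same way as some word in $Z\cap|c|$, and let $Z''=Z\smallsetminus Z'$. These are disjoint closed sets, so
\[
\T(x)\cong H_*(P,P\smallsetminus Z')\oplus H_*(P,P\smallsetminus Z'').
\]
As $|c|$ misses $Z''$, the second component of $\zeta_0$ is zero, so the first is not. If $v_*\in G$, then $vc$ also represents $\zeta_0$ and must therefore meet $Z'$. So there are $w,w'\in Z\cap|c|$ with $v_*w_*=w'_*$ on $F$. Evaluating at $w_*^{-1}\zeta$ gives $v_*\zeta\in F'$.
\end{proof}

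\begin{lemma}\label{LEMTrivial}
$\T$ is trivial over some ball.
\end{lemma}
\begin{proof}
By \eqref{EQTransport}, $P$ is a countable union of compact sets $N$ on each of which $w_*\zeta_0$ depends only on $e(w)$. By Baire's theorem, one of the sets $e(N)$ contains an open ball $V$. If $w,w'\in N$ and $e(w)=e(w')$, then $w_*^{-1}w'_*\in G$. So for each $G$-orbit $O$ the finite set $O_y=w_*O$, where $w\in N\cap e^{-1}(y)$, depends only on $y\in V$.

Extend the elements of $O_y$ to local sections. By \eqref{EQTransport} and compactness of $N$, their values at any $y'$ near $y$ make up $O_{y'}$. These values are distinct because $\#O_{y'}=\#O$. Thus $\bigcup_{y\in V}O_y$ is a covering space of the ball $V$, and hence a disjoint union of sections over $V$.

So each element of $\T|_V$ lies on a section over $V$, and each nonzero element lies on a nowhere vanishing one. Two continuous sections that agree at a point agree near it. The zero set of any continuous section over $V$ is therefore closed as well as open, which gives uniqueness.
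\end{proof}

\begin{proof}[Proof of Theorem \ref{THMOpen}]
Lemmas \ref{LEMDegree} and \ref{LEMTrivial} give a $d$-chain $c$ and a small closed ball $B$, disjoint from $e(|\partial c|)$, such that $e_*c$ is nonzero in $H_d(M,M\smallsetminus B)$.

For a $C^1$-close system, Remark \ref{REMFoliations}(1) lets us write the old and the new local leaf of a point $y$ as graphs over the same disk. For small $t$, let $\tilde\psi^i_t(y)$ be the point of the new graph that corresponds to $\psi^i_t(y)$. For $t$ in a bounded range, compose a fixed number of such maps. We obtain a continuous map $(w,y)\mapsto\tilde h_w(y)$, for $w$ in any given compact set of words, with values in the new class of $y$. It converges uniformly to $h_w(y)$ as the perturbation tends to zero.

For a small perturbation, $\tilde e(w)=\tilde h_w(x)$ is homotopic to $e$ as a map $(|c|,|\partial c|)\to(M,M\smallsetminus B)$. So $\tilde e_*c$ is nonzero in $H_d(M,M\smallsetminus\{y\})$ for every $y\in B$, and $B\subset\tilde e(|c|)$ lies in one new class. By compactness, $M$ is covered by finitely many compact sets, each sent into $\operatorname{int}B$ by some $h_w$. The same then holds for $\tilde h_w$, so every new class meets $B$.
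\end{proof}

\section{Density}\label{SECDensity}
\begin{definition}[Barrier]
A point $y$ is an \emph{$n$-barrier} if there is a point $o$ with $d(o,y)=1/n$ such that no $su$-path from $y$ inside the open ball $B(y,1/n)$ meets the open ball $B(o,1/n)$.
\end{definition}

By Remark \ref{REMSmoothing} it suffices to prove Theorem \ref{THMDense} for $r=\infty$, and in the volume-preserving category we may let the volume vary with the flow. From now on that category consists of pairs of a smooth vector field and a smooth invariant volume. All four categories are Baire spaces in the $C^\infty$ topology.

\begin{proposition}[Removing barriers]\label{PRPLocal}
For each smooth partially hyperbolic $X_0$ there is $T_*$ with the following property. Every point $y_*$ with $\varphi^ty_*\ne y_*$ for $0<t\le T_*$ has a neighborhood $V$ such that, for each $n$, $X_0$ is a $C^\infty$ limit within its category of flows without $n$-barriers in $\overline V$.
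\end{proposition}

\begin{proof}[Proof of Theorem \ref{THMDense}]
Openness is Theorem \ref{THMOpen}. For $V$ in a countable base of $M$, let $\mathcal B(V,n)$ be the set of flows with an $n$-barrier in $\overline V$. It is closed by Remark \ref{REMFoliations}(1) and compactness. The flows that lie in the boundary of no $\mathcal B(V,n)$ form a residual set. We show that any such $X_0$ is accessible.

If it is not, some class has empty interior. Take $K$ and $W$ for this class from Proposition \ref{PRPPiece}. The set $K$ contains a disk in a stable leaf, and a stable leaf contains at most one periodic or fixed point. So $K$ contains a nonperiodic point. Choose $o\notin K$ very near it, and let $y_*$ be a point of $K$ nearest to $o$. Then $\varphi^ty_*\neq y_*$ for $0<t\le T_*$, since this is an open condition. Moving $o$ toward $y_*$ along a shortest geodesic shows that $y_*$ is an $n$-barrier for large $n$. For a small $V\ni y_*$, Proposition \ref{PRPLocal} now puts $X_0$ in the boundary of $\mathcal B(V,n)$, a contradiction.
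\end{proof}

The rest of the paper proves Proposition \ref{PRPLocal}. Random perturbations were used to obtain accessibility, under pinching and coherence hypotheses, by Leguil and Zhang \cite{LZ}.

\subsection*{Definitions}
Rescale time so that $\|D\varphi^1|E^s\|<\min\{1,\mathfrak m(D\varphi^1|E^{cu})\}$, and likewise for the reversed flow. Choose $T_*\ge20$ so that, for all nearby flows and $t\ge T_*$, both $D\varphi^t|E^s$ and $D\varphi^{-t}|E^u$ have norm at most $1/10$.

Take a flow box $\Sigma\times[-5,5]$ with coordinates $z=(\bar z,z_d)$, in which $y_*=0$ and $X_0=\partial_d$. We call $\partial_d$ \emph{vertical} and say that $z$ lies \emph{over} $\bar z$. We choose the coordinates so that an invariant volume is the standard one, and so that a contact form is $dz_d+\omega_0(\bar z,d\bar z)$ with $\omega_0$ a constant symplectic form. In the Hamiltonian case we take $(\bar z,z_d,H)$ to be Darboux coordinates. Outside the contact case put $\omega_0=0$.

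Let $\pi_s,\pi_u$ be the projections of $\R^d=T_{y_*}M$ onto $E^s(y_*)$ and $E^u(y_*)$ given by the splitting. Both annihilate $\partial_d$. Let $\Omega$ be a small ball around $y_*$, and let $V$ be the concentric ball with a quarter of the radius. Let $\mathcal U$ consist of the vector fields in a small $C^2$ neighborhood of $X_0$ that equal $X_0$ on $\Sigma\times[-1,1]$. We may assume the following for all $X\in\mathcal U$.
\begin{itemize}
\item No orbit returns from $\Omega$ to $\Omega$ at a time $1\le|t|\le T_*$.
\item The local strong leaves in $\Omega$ are almost parallel to those at $y_*$, so that $\pi_s$ and $\pi_u$ are almost isometric on the respective leaves.
\end{itemize}

For small $\xi\in E^s(y_*)$, let $S_\xi z$ be the point of the local stable leaf of $z$ with $\pi_s(S_\xi z-z)=\xi$. We call $(z,S_\xi z)$ a stable leg with \emph{letter} $\xi$. Define $U_\xi$ and unstable legs in the same way. Since $S_\xi$ acts on each fiber of $\pi_s$ by a holonomy, Remark \ref{REMFoliations}(2) and Fubini's theorem give $\theta\in(0,1)$ with
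\begin{equation}\label{EQHolonomy}
d(S_\xi z,S_{\xi'}z')\le C\big(d(z,z')^\theta+|\xi-\xi'|\big),\qquad C^{-1}|A|\le|S_\xi A|\le C|A|,
\end{equation}
where $|A|$ is Lebesgue measure. The same holds for $U_\xi$.

Fix $n$ and $r\ge2$. We will construct a $C^r$-small perturbation. Put
\[
N=2r+9,\qquad m=4d(N+1)+2,\qquad\kappa=d(N+2)+2.
\]
All letters will have size at most $2\eta$. Here $\eta$ is so small that paths with $4m$ legs have diameter much less than $1/n$ and than the radius of $V$. Paths start near $\overline V$, so they stay well inside $\Omega$. Their legs alternate between unstable and stable, and the endpoints $z_0,z_1,\dots$ of the legs are the \emph{corners}. A \emph{random letter} is uniformly distributed in a ball of radius $\eta$, centered at $0$ unless stated otherwise, and different letters are independent. A \emph{random step} from $z$ is $S_\xi z$ or $U_\xi z$ for a random $\xi$.

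Constants $C$ and $c\in(0,1)$ are uniform in $X\in\mathcal U$ and in the points considered. They do not depend on the quantities $L,\lambda,\varrho,\rho$ below.

\subsection*{Legs and the orbits of their corners}
Up to a small error, a leg is determined by finite pieces of the orbits of its two endpoints.

\begin{definition}[$L$-leg]
Let $L\ge5$. A pair $(q,q')$ in $\Omega$ with $|\pi_s(q'-q)|\le2\eta$ is a \emph{stable $L$-leg} of $X\in\mathcal U$ if some $X'\in\mathcal U$ has a stable leg $(p,p')$ with
\[
\varphi_X^tq=\varphi_{X'}^tp\quad\text{and}\quad\varphi_X^tq'=\varphi_{X'}^tp'\qquad\text{for }4\le t\le L.
\]
Its letter is $\pi_s(q'-q)$. Unstable $L$-legs are defined by reversing time.
\end{definition}

\begin{lemma}\label{LEMLeg}
If $(q,q')$ is a stable $L$-leg with letter $\xi$, then $d(q',S_\xi q)\le Ce^{-cL}$. The same holds for unstable $L$-legs.
\end{lemma}
\begin{proof}
Choose continuous functions $\nu<1$ and $\gamma$ with $\|D\varphi^1|E^s\|<\nu<\gamma<\mathfrak m(D\varphi^1|E^{cu})$. Let $\nu_i,\gamma_i$ be their products over $\varphi^4q,\dots,\varphi^{i-1}q$, and put $q''=S_\xi q$. For $4\le i\le L$, both $\varphi^iq'$ and $\varphi^iq''$ are within $C\nu_i\operatorname{diam}\Omega$ of $\varphi^iq$. We have $q''-q'\in E^{cu}(y_*)$. As $\Omega$ and $\mathcal U$ are small, the difference of $\varphi^iq''$ and $\varphi^iq'$, read in exponential charts, stays in a narrow invariant cone around $E^{cu}$ and has length at least $C^{-1}\gamma_i\,d(q',q'')$. So $d(q',q'')\le C\nu_i/\gamma_i$. Take $i=\lfloor L\rfloor$.
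\end{proof}

Together with \eqref{EQHolonomy} this gives \emph{shadowing}. Suppose that $j\le4m$ consecutive $L$-legs have gaps of size at most $\varepsilon\ge e^{-cL}$. Then a true path with the same letters that starts within $\varepsilon$ of the first one follows them within $C\varepsilon^{\theta^j}$.

\begin{definition}[Clear path]
Given $L$, a path with corners $z_0,z_1,\dots$ is \emph{$\lambda$-clear} if $d(\varphi^tz_i,z_l)>\lambda$ for all $i\ge0$, $l\ge1$ and $|t|\le L+5$, except when $i=l$ and $|t|<1$.
\end{definition}

An orbit segment of duration $O(L)$ meets $\Omega$ in $O(L)$ vertical segments, on which $\pi_s$ and $\pi_u$ are constant. Hence
\begin{equation}\label{EQOrbit}
\Prob(\text{a random step lands within $\lambda$ of a given such segment})\le CL\lambda.
\end{equation}

\begin{lemma}\label{LEMClear}
A path from a given point with at most $2m$ random letters, not necessarily centered at $0$, is $\lambda$-clear with probability at least $1-CL\lambda^c$.
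\end{lemma}
\begin{proof}
Let $z$ be a random unstable step from a given point, and let $q$ be either a given point or $z$ itself. For $j\in\mathbb Z$, let $p_j$ be the probability that $d(\varphi^tz,q)\le\lambda$ for some $t\in[j,j+1]$, where we require $|t|\ge1$ if $q=z$. We claim that
\begin{equation}\label{EQGrowth}
p_j\le C\lambda\quad(j\ge0),\qquad p_j\le C\lambda e^{C|j|}\quad(j<0).
\end{equation}
Suppose that $(z,q,t)$ and $(z',q',t')$ are two such occurrences, and that $\varphi^jz,\varphi^jz'$ lie in one unstable ball of a small fixed radius $r_0$. Since $\pi_u$ is constant on verticals,
\[
|\pi_u(\varphi^tz-\varphi^tz')-\pi_u(q-q')|\le C\lambda.
\]
If $q$ is given, the second term vanishes. If $q=z$, then $|t|>T_*$, so one of the two terms is at least twice as long as the other. In both cases $\varphi^jz$ and $\varphi^jz'$ are $C\lambda$-close in their leaf.

For $j<0$, the image under $\varphi^j$ of the disk in which $z$ ranges is covered by boundedly many $r_0$-balls, and \eqref{EQGrowth} follows. For $j\ge0$, cover this image by the $r_0$-balls around a maximal $r_0$-separated subset. They have bounded overlap, and their preimages lie in a bounded part of the leaf. By bounded distortion, the occurrences fill a proportion at most $C\lambda$ of each preimage. This proves \eqref{EQGrowth}. It holds for stable steps with time reversed.

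Now fix $i$ and $l$ in the definition of clearness. If $i<l$, use \eqref{EQOrbit}. Suppose that $i\ge l$ and, by symmetry, that the leg ending at $z_i$ is unstable. Condition on the earlier corners. By \eqref{EQGrowth}, the times $t\ge-t_0$ contribute at most $CL\lambda e^{Ct_0}$. A violation at a time $t<-t_0$ implies
\[
d(\varphi^tz_{i-1},z_l)\le\lambda':=\lambda+Ce^{-ct_0}.
\]
This has probability at most $CL\lambda'$. Indeed, if $i=l$ we use \eqref{EQOrbit}, and if $i>l$ we use the first bound of \eqref{EQGrowth} for the stable step that ends at $z_{i-1}$. Take for $t_0$ a small multiple of $\log(1/\lambda)$.
\end{proof}

From now on $c$ is a fixed constant for which Lemmas \ref{LEMLeg} and \ref{LEMClear} hold.

\subsection*{The perturbations}
For $v\in\R^d$ put
\[
\tau_v(z)=z+A_zv,\qquad A_zv=v+\omega_0(\bar z,\bar v)\,\partial_d.
\]
Then $\tau_v^{-1}=\tau_{-v}$, and $A_z$ is unipotent and preserves $\ker\pi_u$. Outside the contact case $\tau_v$ is a translation.

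A \emph{tube} is a set $Q\times I$, where $Q\subset\Sigma$ is an open cube of small side $\varrho$ and $I\subset(1,3)$ is an open interval. The \emph{core} of $Q$ consists of its points at distance at least $\varrho^2$ from $\partial Q$. The next lemma is the only step of the construction that depends on the category.

\begin{lemma}\label{LEMTube}
Fix $I$. For small $\varrho$ and $|v|\le2\varrho^N$ there is a perturbation of $X_0$ within its category, continuous in $v$ and trivial for $v=0$, with these properties.
\begin{enumerate}
\item It is compactly supported in $Q\times I$ and has $C^r$ size at most $\varrho^2$ (for forms and Hamiltonians, $C^{r+1}$ size).
\item An orbit that starts at a point $z$ below $\Sigma\times I$ and is above it at time $t$ is then at $\sigma(z)+t\partial_d$. The \emph{scattering map} $\sigma$ is a diffeomorphism of $\Sigma\times\R$ that commutes with vertical translations, is supported over $Q$, is $\varrho^2$-close to the identity in $C^1$, and equals $\tau_v$ over the core.
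\end{enumerate}
\end{lemma}
\begin{proof}
Let $\chi(\bar z)$ be a cutoff function on $Q$ that equals $0$ within $\varrho^2/4$ of $\partial Q$ and $1$ beyond $\varrho^2/2$, with $\|\chi\|_{C^j}\le C\varrho^{-2j}$. We cut off the vector field $z\mapsto A_zv$, whose time-1 map is $\tau_v$, to a field $Y$ independent of $z_d$.

In the first two categories, the vertical component of $Y$ is $\chi v_d$. The horizontal component $\bar Y$ is given by $\iota_{\bar Y}d\bar z=d(\chi\alpha)$, where $d\bar z$ is the volume form of $\Sigma$ and $\alpha$ is a linear primitive of $\iota_{\bar v}d\bar z$. In the contact category, $Y$ has contact Hamiltonian $\chi\cdot(v_d+2\omega_0(\bar z,\bar v))$. So $Y$ preserves the volume or the contact form, and $\|Y\|_{C^{r+2}}\le C\varrho^{N-2(r+3)}=C\varrho^3$.

Let $\beta(z_d)$ rise from $0$ to $1$ within the middle third of $I$. With $Y^t$ denoting the flow of $Y$, put $\Psi(z)=Y^{\beta(z_d)}(z)$. Push $X_0$ and the form forward by $\Psi$. Below that middle third $\Psi$ is the identity, and above it $\Psi=\sigma:=Y^1$ preserves $X_0$ and the form. This gives (1) and (2).

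In the Hamiltonian category, take the linear function of $(\bar z,H)$ whose Hamiltonian field is $v$. Multiply it by $\chi$ and by a fixed cutoff in $H$ to get a function $G$, and let $\Psi$ be the time-1 map of $\beta G$. The flow of $G$ preserves $H$, so $H\circ\Psi^{-1}$ differs from $H$ only where $z\in Q\times I$. It is the required Hamiltonian. The tubular projection moves points of its zero level by much less than $\varrho^2$, so (1) and (2) hold after the identification with $M$.
\end{proof}

Let $\rho$ be small. We choose the remaining scales in the following order:
\[
\rho_j=\rho^{2^j},\qquad
\rho_*=\rho^{4(\kappa+1)/c},\qquad
\Delta=\rho_*^{(N+d+1)/\theta},\qquad
\delta=\Delta^{2/\theta^{4m}}.
\]
Let $J$ be the least index with $\rho_J\le\delta$; it does not depend on $\rho$. Let $L$ be a constant multiple of $\log(1/\rho)$ so large that $e^{-c\theta^{2m}L}\le\rho_J^3$. All statements below are for sufficiently small $\rho$.

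Fix disjoint intervals $I_J<\dots<I_0$ in $(1,3)$. \emph{Layer $j$} consists of the tubes $Q\times I_j$, where $Q$ runs over the cubes of a grid of side $\rho_j$ that meet the projection of $\Omega$. The \emph{past layer} consists in the same way of tubes $Q\times(-3,-1)$ of side $\rho_*$. There we apply Lemma \ref{LEMTube} with time reversed. We denote a tube by its cube $Q$. Orient the grids so that the vertical hyperplanes over their faces contain neither $E^s(y_*)$ nor $E^u(y_*)$. Then, for a grid of side $\varrho$,
\begin{equation}\label{EQGrid}
\Prob(\text{a random step lands over a given cube or within $4\varrho^2$ of a face})\le C\varrho.
\end{equation}

Give the tubes independent parameters $a_Q$. In layer $j$, $a_Q$ is uniform in the ball of radius $\rho_j^N$ in $\R^d$. In the past layer it is uniform in the ball of radius $\rho_*^N$ in $\ker\pi_u$. Lemma \ref{LEMTube} with $v=a_Q$ in each tube defines $X_a\in\mathcal U$, which is $C\rho^2$-close to $X_0$ in $C^r$. In terms of the scattering maps of the layers, on $\Omega$ we have
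\[
\varphi_a^4=\varphi_0^4\circ\sigma_0\circ\dots\circ\sigma_J,\qquad
\varphi_a^{-4}=\varphi_0^{-4}\circ\sigma_*.
\]
A passage of the orbit of a point of $\Omega$ through a tube is \emph{direct} if it occurs during $|t|\le4$. Suppose that a path is $\lambda$-clear and that a corner $z_l$, $l\ge1$, lies over a cube of side much less than $\lambda$. Then during $|t|\le L$ the orbits of the corners make no passage through this tube other than the direct one of $z_l$.

\subsection*{Many paths with a common end}
In this subsection, paths have $2m$ legs, start at a given point $y$, and begin with an unstable leg. We first show that their endpoints are spread out at scale $\delta$, up to a loss that does not depend on $\delta$.

\begin{lemma}\label{LEMSpread}
Fix the first letter, a ball $B$ of radius $5\delta$, and the parameters of a set $D$ of at most $L^3$ tubes. If the other letters and parameters are random, then the probability that the path is $\frac12\rho^{1/2}$-clear and ends in $B$ is at most
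\[
\Lambda:=\rho^{-d(N+2)}\delta^d.
\]
\end{lemma}
\begin{proof}
Let $F_j$ be the set of points that lie over a cube of layer $j$ belonging to $D$, or within $3\rho_j^2$ of a face of that grid. Let $F_j^+$ be its $\rho_j^2$-neighborhood. By \eqref{EQGrid}, a random step lands in $F_j^+$ with probability at most $\rho_j^{1/2}$.

Call $z_3,z_5,\dots,z_{2m-1}$ the \emph{candidates}. Each ends a random unstable leg and begins a random stable one. All $m-1$ of them lie in $F_J$ with probability at most $\rho_J^{(m-1)/2}\le\delta^d$. Otherwise, let $j$ be least such that some candidate $z_l$ is outside $F_j$, and let $Q\notin D$ be its cube in layer $j$. If $j\ge1$, all candidates lie in $F_{j-1}$. We estimate the probability of the event in the lemma for given $j,l,Q$. Fix all parameters except $v=a_Q$, and let $X^0$ be the field with $v=0$.

Put $\sigma=\sigma_{j+1}\circ\dots\circ\sigma_J$, which is $\rho_j^3$-close to the identity in $C^1$, and let $g_v=\sigma^{-1}\tau_v\sigma$. On our event, $\sigma z_l$ lies over the core of $Q$. By clearness, $(g_vz_l,z_{l+1})$ and all legs other than $(z_l,z_{l+1})$ are $L$-legs of $X^0$.

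Define points $z_i^0$ using the leaves of $X^0$ and the same letters $\xi_i$, with one exception:
\[
\zeta=g_vz_l^0,\qquad z_{l+1}^0=S_{\xi'}\zeta,\qquad\xi'=\xi_{l+1}-\pi_s(\zeta-z_l^0).
\]
By Lemma \ref{LEMLeg}, \eqref{EQHolonomy} and the choice of $L$, we have $d(z_i,z_i^0)\le C\rho_J^3$ on our event. So $z^0_{2m}$ lies in the doubled ball $2B$, and if $j\ge1$ the candidates among the $z_i^0$ lie in $F_{j-1}^+$. We bound the probability of these consequences.

The points $z_i^0$ with $i\le l$ do not depend on $v$. If $j\ge1$, each candidate before $z_l^0$ contributes a factor $\rho_{j-1}^{1/2}$. Given $\xi_1,\dots,\xi_l$, the pair $(\zeta,\xi')$ has density at most $C\rho_j^{-Nd}$, and $|\xi'|\le2\eta$. For fixed $\xi',\xi_{l+2},\dots,\xi_{2m}$, change variables from $\zeta$ to $q=z^0_{2m}$. By \eqref{EQHolonomy} this costs a constant factor. For fixed $q\in2B$, the candidates after $z_l^0$ are now corners of the path that runs backward from $q$ with the random letters $-\xi_{2m},\dots,-\xi_{l+2}$. If $j\ge1$, each of them also contributes $\rho_{j-1}^{1/2}$. Integration over $q$ contributes $C\delta^d$.

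For $j\ge1$ the probability is therefore at most
\[
C\rho_j^{-Nd}\rho_{j-1}^{(m-2)/2}\delta^d=C\rho_j^d\delta^d,
\]
and for $j=0$ it is at most $C\rho^{-Nd}\delta^d$. Sum over $j$, $l$, and the at most $\rho_j^{-d}$ cubes $Q$.
\end{proof}

\begin{lemma}\label{LEMFan}
Let $k\ge2$ be an integer. For $a$ outside a set of probability $C_k\delta^{-d}\rho^k$ there is a \emph{fan} at $y$: a ball $B$ of radius $\delta$ and a set $\Xi$ of letters, of probability at least $\rho^\kappa$, such that each $\xi\in\Xi$ is the first letter of a $\rho^{1/2}$-clear path from $y$ to $B$.
\end{lemma}
\begin{proof}
Cover $\Omega$ by at most $C\delta^{-d}$ open balls $B$ of radius $\delta$. For given $a$, let $F(\xi,B)$ be the probability that a random path with first letter $\xi$ is $\rho^{1/2}$-clear and ends in $B$. We claim that
\begin{equation}\label{EQMoment}
\mathbb E_a\,F(\xi,B)^k\le\Lambda^k.
\end{equation}
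To prove this, we approximate a path while reading only a few parameters. The procedure adapts the comparison of decision trees with certificates in \cite{BI}.

Fix a sequence $w$ of letters. Let $\Gamma(a)$ be the family of orbit segments $(\varphi_a^tz_i)_{|t|\le L+5}$ of the corners; we compare such families in the uniform distance. Let $D(a)$ be the set of tubes that the orbits of the corners meet during $|t|\le L'$, where $L'$ is a large constant multiple of $L$. Then $\#D(a)\le s$ for an integer $s=O(L)$. If $a'=a$ on $D(a)$, the legs for $a$ are $L'$-legs for $a'$. By shadowing, $\Gamma(a')$ is then within $Ce^{CL}e^{-c\theta^{2m}L'}\le\delta$ of $\Gamma(a)$.

Start with $E_0=\varnothing$. For $i=0,\dots,2s$, let $a^i$ equal $a$ on $E_i$ and $0$ elsewhere, and put $E_{i+1}=E_i\cup D(a^i)$. If $D(a^i)\cap D(a)\subset E_i$, then some parameter agrees with $a^i$ on $D(a^i)$ and with $a$ on $D(a)$, so $\Gamma(a^i)$ is within $2\delta$ of $\Gamma(a)$. Otherwise $E_{i+1}$ contains a new element of $D(a)$, which happens at most $s$ times.

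Let $\mathcal A$ be the set of families of curves that satisfy the inequalities defining $\rho^{1/2}$-clearness and whose last curve is in $B$ at time $0$. Let $A_w$ be the event that more than $s$ of the $\Gamma(a^i)$ are within $2\delta$ of $\mathcal A$. Then:
\begin{itemize}
\item $A_w$ holds if the path is $\rho^{1/2}$-clear and ends in $B$;
\item $A_w$ implies that the path is $\frac12\rho^{1/2}$-clear and ends in $5B$;
\item $A_w$ is decided by reading $O(L^2)$ parameters, each chosen on the basis of those read before.
\end{itemize}
Let $w_1,\dots,w_k$ be independent random sequences with first letter $\xi$. Condition on $w_1,\dots,w_{i-1}$ and on the at most $L^3$ parameters read for them. The unread parameters keep their original law, so $A_{w_i}$ has conditional probability at most $\Lambda$ by Lemma \ref{LEMSpread}. Hence $\Prob(A_{w_1}\cap\dots\cap A_{w_k})\le\Lambda^k$, which gives \eqref{EQMoment}.

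By Markov's inequality, $\sum_B\int F^k\,d\xi\le(\Lambda/\rho)^k$ outside a set of probability $C\delta^{-d}\rho^k$. By Lemma \ref{LEMClear}, $\sum_B\int F\,d\xi\ge\frac12$ for every $a$. Since $\rho/(2\Lambda)\ge1$, H\"older's inequality gives
\[
\sum_B\Prob_\xi\big(F(\xi,B)>0\big)\ge\rho/(2\Lambda).
\]
So one of the terms is at least $C^{-1}\rho^{d(N+2)+1}\ge\rho^\kappa$.
\end{proof}

\subsection*{Opening the loops}
Two paths of a fan form an almost closed loop. We now use the past layer to open it by a prescribed vector. A \emph{chain} from $x$ to $y$ is a sequence of $4m$ $L$-legs that begins at $x$, ends at $y$, and has gaps of size at most $2\delta$.

\begin{lemma}\label{LEMChain}
Let $k\ge2$, and let $x,y$ be points near $\overline V$ with $d(x,y)\le\Delta$. The probability that $X_a$ has no chain from $x$ to $y$ is at most $C_k\delta^{-d}\rho^k$.
\end{lemma}
\begin{proof}
Fix the parameters of the layers $0,\dots,J$, and write $b$ for those of the past layer. Let $\mathcal N$ be the set of $b$ for which there is a fan at $y$ but no chain from $x$ to $y$. By Lemma \ref{LEMFan} it suffices to show that $\Prob(\mathcal N)\le C_k\rho^k$. The sets below are obtained from projections of Borel sets by Boolean operations, so they are Lebesgue measurable.

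\emph{Step 1: Choosing $k$ loops.}
Consider letters $\boldsymbol\xi=(\xi_1,\dots,\xi_k)$ and distinct past tubes $\mathbf Q=(Q_1,\dots,Q_k)$. Put
\[
\xi_l'=\xi_l+\pi_u(y-x),\qquad y_l=U_{\xi_l}y,\qquad x_l=U_{\xi_l'}x.
\]
Then $\pi_ux_l=\pi_uy_l$ and $d(x_l,y_l)\le C\Delta^\theta$. Call $(\boldsymbol\xi,\mathbf Q)$ \emph{admissible} for $b$ if the following hold.
\begin{enumerate}
\item There are paths $\gamma_0,\dots,\gamma_k$ with $2m$ legs from $y$ to a common ball of radius $\delta$, and $\gamma_l$ has first leg $(y,y_l)$ for $l\ge1$.
\item The points $x_l,y_l$ lie over $Q_l$, at distance at least $2\rho_*^2$ from its faces.
\item During $|t|\le L$, the orbits of $x$, of the $x_l$ and of the corners of these paths make no passage through the tubes $\mathbf Q$, except the direct passages of $x_l$ and $y_l$ through $Q_l$.
\end{enumerate}

Given $b\in\mathcal N$, choose a path $\gamma(\xi)$ of the fan for each $\xi\in\Xi$. The conditions on it are open, so we may take the later letters from a countable set and make the choice measurable. Let $\gamma_0$ be one of these paths, and for $\boldsymbol\xi\in\Xi^k$ let $\gamma_l=\gamma(\xi_l)$. As these paths are clear, $\boldsymbol\xi$ and the cubes of the $y_l$ are admissible provided that, for each $l$,
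\begin{itemize}
\item $y_l$ is not within $3\rho_*^2$ of a face;
\item the one-leg path $(x,x_l)$ is $\rho_*^{1/2}$-clear;
\item $y_l$ is not within $\rho_*^{1/2}$ of the orbits, for $|t|\le L+5$, of the points $x_i$ or of the corners of the paths $\gamma_i$ with $i\ne l$.
\end{itemize}
Fix the letters other than $\xi_l$. By \eqref{EQOrbit}, \eqref{EQGrid} and Lemma \ref{LEMClear}, these conditions exclude a set of $\xi_l$ of probability at most $C_kL\rho_*^{c/2}\le\rho^{\kappa+1}$. So for each $b\in\mathcal N$, the $\boldsymbol\xi$ that belong to an admissible pair have probability at least $\frac12\rho^{\kappa k}$.

\emph{Step 2: A measure-preserving change of parameters.}
Given $(\boldsymbol\xi,\mathbf Q)$ and any $b$, set the parameters of $\mathbf Q$ to zero. Let $p_l=U_{\xi_l}y$ and $p_l'=U_{\xi'_l}x$ be computed for the resulting flow. Define $b'=R_{\boldsymbol\xi,\mathbf Q}(b)$ by keeping the other parameters and replacing $v_l=b_{Q_l}$ with
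\[
v_l'=A_{p_l'}^{-1}(A_{p_l}v_l+p_l'-p_l)\in\ker\pi_u,
\qquad\text{so that}\qquad\tau_{-v'_l}p_l'=\tau_{-v_l}p_l.
\]
The points $p_l,p_l'$ do not depend on $v_1,\dots,v_k$, and the maps $A_z$ are unipotent. So $R_{\boldsymbol\xi,\mathbf Q}$ preserves Lebesgue measure. Moreover $|v_l'-v_l|\le C\Delta^\theta\le\rho_*^{N+d}$. Thus $b'$ lies in the parameter space obtained by enlarging all its balls by the factor $1+\rho_*^d$. There are at most $C\rho_*^{1-d}$ past tubes, so this enlargement at most doubles the volume.

Suppose that $(\boldsymbol\xi,\mathbf Q)$ is admissible for $b$. Then $(y,\tau_{v_l}y_l)$ and $(x,\tau_{v_l}x_l)$ are unstable $L$-legs for the flow with the parameters of $\mathbf Q$ set to zero. By Lemma \ref{LEMLeg}, $\tau_{v_l}y_l$ and $\tau_{v_l}x_l$ are within $Ce^{-cL}$ of $p_l$ and $p_l'$, respectively. Hence
\[
x_l':=\tau_{-v_l'}\tau_{v_l}x_l\quad\text{satisfies}\quad d(x_l',y_l)\le Ce^{-cL}\le\delta.
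\]
The point $x_l'$ lies over the core of $Q_l$, so $\varphi_{b'}^{-4}x_l'=\varphi_b^{-4}x_l$. By (3), $(x,x_l')$ is an unstable $L$-leg for $b'$ with letter $\xi_l'$. Also by (3), all legs of $\gamma_0$ and all but the first leg of $\gamma_l$ are $L$-legs for $b'$. So $b'$ has a chain $\mathcal C_l$ from $x$ to $y$: take $(x,x_l')$, continue along $\gamma_l$, and return along $\gamma_0$. Furthermore, by Lemma \ref{LEMLeg},
\begin{equation}\label{EQOver}
U_{\xi_l'}x,\text{ computed for $b'$, lies over }Q_l.
\end{equation}

\emph{Step 3: Counting preimages.}
Define the \emph{trace} of a chain as the set of past tubes met, within time $L$, by the forward orbits of the endpoints of its stable $L$-legs and the backward orbits of the endpoints of its unstable ones. A trace has at most $CL$ elements, and a chain remains a chain under all changes of $b$ off its trace.

Suppose that $b'=R_{\boldsymbol\xi,\mathbf Q}(b)$ with $b\in\mathcal N$ and $(\boldsymbol\xi,\mathbf Q)$ admissible for $b$. Since $b$ has no chain, $\mathbf Q$ meets the trace of every chain of $b'$ from $x$ to $y$. It is minimal with this property, because it meets the trace of $\mathcal C_l$ only in $Q_l$.

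A family of sets of size at most $CL$ has at most $(CL)^k$ minimal transversals with $k$ elements. Indeed, each can be built in $k$ steps by taking the first set of the family not yet met and choosing one of its elements. So a given $b'$ allows at most $k!\,(CL)^k$ tuples $\mathbf Q$. For each of them, \eqref{EQOver} and \eqref{EQGrid} confine $\boldsymbol\xi$ to a set of probability at most $(C\rho_*)^k$.

Let $\mathcal N_{\boldsymbol\xi,\mathbf Q}$ be the set of $b\in\mathcal N$ for which $(\boldsymbol\xi,\mathbf Q)$ is admissible, and extend $\Prob$ to the enlarged parameter space as a multiple of Lebesgue measure. The three steps and Fubini's theorem give
\[
\tfrac12\rho^{\kappa k}\,\Prob(\mathcal N)
\le\sum_{\mathbf Q}\int\Prob(\mathcal N_{\boldsymbol\xi,\mathbf Q})\,d\boldsymbol\xi
=\sum_{\mathbf Q}\int\Prob(R_{\boldsymbol\xi,\mathbf Q}\,\mathcal N_{\boldsymbol\xi,\mathbf Q})\,d\boldsymbol\xi
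\le2\,k!\,(CL\rho_*)^k.
\]
Since $L\rho_*\le\rho^{\kappa+1}$, we obtain $\Prob(\mathcal N)\le C_k\rho^k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PRPLocal}]
Take a $\delta$-dense set of at most $C\delta^{-d}$ points in a small neighborhood of $\overline V$. As $\delta$ is a fixed power of $\rho$, we can fix $k$ with $\rho^k\le\delta^{3d+1}$. By Lemma \ref{LEMChain}, for small $\rho$ there is an $a$ such that $X_a$ has a chain from $x$ to $y$ for all points $x,y$ of this set with $d(x,y)\le\Delta$.

Let $x'\in\overline V$ and $d(o,x')=1/n$. Let $y'$ be the point at distance $\Delta/2$ from $x'$ on a shortest geodesic to $o$. Take a chain between points that are $\delta$-close to $x'$ and $y'$. By shadowing, the $su$-path from $x'$ with the same letters ends within $C\delta^{\theta^{4m}}=C\Delta^2<\Delta/2$ of $y'$, and hence in $B(o,1/n)$. By the choice of $\eta$ it stays in $B(x',1/n)$. So $X_a$ has no $n$-barrier in $\overline V$. Finally, $X_a\to X_0$ in $C^r$ as $\rho\to0$, and $r$ was arbitrary and was chosen after $V$.
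\end{proof}

\end{document}
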